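\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,booktabs,fullpage}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cF}{\mathscr F}
\newcommand{\cD}{\mathscr D}
\newcommand{\cO}{\mathscr O}
\newcommand{\cA}{\mathscr A}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Tower}{\mathtt{Tower}}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Birational models of the $D$ tower]{A short proof of the Laza--O'Grady prediction for the $D$ tower}
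\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Laza and O'Grady predicted the variation of the models $\Proj R(\cF(N),\lambda+\beta\Delta)$ of the locally symmetric variety attached to the lattice $U^2\oplus D_{N-2}$, for $N\ge15$. The case $N=18$ has been proved by variation of GIT, and the case $N=19$ (quartic $K3$ surfaces) by K-stability. We prove the prediction for every $N\ge 15$, working only with automorphic forms. We construct one form for each stratum of the $D$ tower. Finite generation follows by induction on the strata, and the walls and flips are read off from the degrees of these forms.
\end{abstract}
\maketitle

\section*{Introduction}
The period map identifies a GIT moduli space of $K3$ surfaces birationally with the Baily--Borel compactification of a locally symmetric variety, and one would like to factor this map into elementary steps. Looijenga \cite{Loo} showed that the factorization is often governed by a hyperplane arrangement in the period domain. His theory does not cover quartic surfaces, where the hyperplanes meet in too high a codimension.

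Laza and O'Grady \cite{LO} placed the quartic case in a tower of $N$-dimensional varieties $\cF(N)$, attached to the lattices $U^2\oplus D_{N-2}$. For $N=18,19,20$ these are the period spaces of hyperelliptic quartics, of quartics, and of double EPW sextics up to duality. Each $\cF=\cF(N)$ carries the Hodge class $\lambda$ and a Heegner $\QQ$-divisor $\Delta$. Put
\[
\cF(N,\beta):=\Proj R(\cF,\lambda+\beta\Delta).
\]
The main result of \cite{LO} is a conjectural description of these models (Prediction 5.1.1). It involves finitely many subvarieties $X\subset\cF$, each labelled by an integer $t(X)$; we recall them in Definition~\ref{dfn:tower}. We prove this description.

\begin{mainthm}
Let $N\ge15$.
\begin{enumerate}
\item The ring $R(\cF,\lambda+\beta\Delta)$ is finitely generated for every rational $\beta\ge0$.
\item The walls of the Mori chamber decomposition of $\{\lambda+\beta\Delta\mid\beta>0\}$ are exactly the values $\beta=1/k$ with $k\in\{1,\dots,N-10\}$, $k\neq N-11$.
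\item At such a wall there are birational morphisms
\[
\cF(N,\tfrac1k-\epsilon)\xrightarrow{\ \phi_+\ }\cF(N,\tfrac1k)\xleftarrow{\ \phi_-\ }\cF(N,\tfrac1k+\epsilon).
\]
The exceptional locus of $\phi_+$ is the union of the strict transforms of the $X$ with $t(X)=k$. For $k\ge2$ the diagram is a flip. For $k=1$, $\phi_+$ contracts the strict transform of $\supp\Delta$, and $\phi_-$ is an isomorphism.
\end{enumerate}
\end{mainthm}

For $N=18$ this is due to Laza and O'Grady \cite{LO2}, who analyze the variation of GIT for $(2,4)$ complete intersection curves; another approach is in \cite{ADL1}. For $N=19$ it is due to Ascher, DeVleming and Liu \cite{ADL2}. Their proof builds on the case $N=18$, uses the existence and projectivity of K-moduli spaces, and determines all wall crossings for pairs formed by $\PP^3$ and a quartic. We know of no earlier proof for any other $N$. Those papers also give modular meanings to the intermediate models and describe the flipped loci in terms of singularities, which we do not attempt.

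\medskip

Our proof uses no stability analysis, no minimal model program, and nothing about the Baily--Borel boundary except its dimension. For each $X$ we find a section $s_X$ of a multiple of $t(X)\lambda+\Delta$, defined on all of $\cF$, whose zeros on $X$ lie in smaller strata. With one exception, $s_X$ is an elementary symmetric function of the fractions $(v,z)^{-m}$, where $v^\perp$ runs over the arrangement. For the remaining stratum we use the Borcherds product of $\theta_3^{14-N}/\eta^{12}$. If $N\le26$ this suffices. If $N\ge27$ the product gives a section with unwanted poles, which we remove by two classical theorems of Grothendieck and Zariski. The rest is commutative algebra.

Several ingredients come from earlier work. Poincar\'e series with poles on an arrangement are a basic tool of Looijenga \cite{Loo}; see also \cite{WW} for rings of such meromorphic forms. For $N\le10$ our Borcherds product is the one studied by Borcherds \cite{B96}, Yoshikawa \cite{Yos} and Gritsenko \cite{Gri}. For $N\le17$ its divisor is the Gritsenko relation of \cite{LO}, where its effect on the walls was discovered. Deducing finite generation from that of a restricted algebra is familiar from Shokurov's work on flips \cite{Sho}, and obtaining flips from a torus action is standard \cite{Tha,HK}.

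\subsection*{Structure of the paper}
Section~\ref{sec:tower} describes the $D$ tower in terms of odd unimodular lattices. In Section~\ref{sec:forms} we construct the sections $s_X$; a reader interested in $N\le 26$ may skip Subsection~\ref{subsec:large}. Section~\ref{sec:proof} proves the Main Theorem. In Section~\ref{sec:pic} the same theta functions give short proofs of the Borcherds relations and the Picard number formula of \cite{LO}, which are not needed for the Main Theorem.

\section{$D$ lattices and the strata of the tower}\label{sec:tower}
We replace the decorated $D$ lattices of \cite{LO} by their odd unimodular overlattices. The intersections of the relevant hyperplanes are then determined by parity and the Cauchy--Schwarz inequality.

\subsection{Odd unimodular lattices}\label{subsec:odd}
For $d\ge3$ let $L_d:=U^2\oplus\langle-1\rangle^{d-2}$, the unique odd unimodular lattice of signature $(2,d)$. A \emph{unit} is a vector of square $-1$. A vector $c$ is \emph{characteristic} if $(c,v)\equiv v^2\pmod2$ for all $v$. The characteristic vectors of $L_d$ are non-zero, are congruent to each other modulo $2L_d$, and satisfy $c^2\equiv2-d\pmod8$. All congruences involving $N$ or $d$ below are modulo $8$.

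Fix $N\ge3$ and put $L:=L_N$. Its even sublattice is $\Lambda=U^2\oplus D_{N-2}$, and $\Lambda^\vee$ consists of $L$ and the halves of the characteristic vectors. Write $\Lambda^\vee/\Lambda=\{0,\xi,\zeta,\zeta'\}$, where $\xi$ is the class of the odd vectors of $L$. An isometry of $\Lambda$ fixes $\xi$ exactly when it preserves $L$. Hence the variety of \cite{LO} is
\[
\cF=\cF(N)=\Gamma\backslash\cD,\qquad\Gamma=O^+(L),
\]
where $\cD$ is a component of $\{[z]\in\PP(L_\CC)\mid z^2=0,\ (z,\bar z)>0\}$. Let $\pi\colon\cD\to\cF$ be the quotient map. The variety $\cF$ is normal and $\QQ$-factorial. By \cite{BB} it has a normal projective compactification $\cF^*$, with boundary of dimension at most $1$, on which the class $\lambda$ defined by $\cO_\cD(-1)$ is ample.

The nodal and hyperelliptic divisors $H_n$ and $H_h$ are the images of the hyperplanes $v^\perp$ with $v$ non-characteristic of square $-2$ and $-1$ respectively. The unigonal divisor $H_u$ comes from the characteristic vectors with $-8<c^2<0$, and is zero if $N\equiv2$. These divisors are irreducible by Eichler's criterion \cite[Prop.~3.3]{GHS}. By definition $\Delta=\frac12(H_h+H_u)$ if $N\equiv3,4$, and $\Delta=\frac12H_h$ otherwise.

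For primitive $v$ with $v^2<0$, the map $\pi$ ramifies along $v^\perp$, with index $2$, exactly when the reflection in $v$ preserves $L$, that is, when $v^2\in\{-1,-2\}$. Therefore
\[
\pi^*\Delta=\sum_{v\in\cA}v^\perp,\qquad
\cA:=\{\text{units, and characteristic vectors of square }-2\}/\pm1 .
\]
For $x=\pi[z]$ let $\cA(z):=\{v\in\cA\mid(v,z)=0\}$ and $\nu(x):=|\cA(z)|$.

\begin{lemma}\label{lmm:units}
Distinct units in $\cA(z)$ are orthogonal. If $|\cA(z)|\ge2$, then $\cA(z)$ lies in the span of its units.
\end{lemma}
\begin{proof}
The lattice $z^\perp\cap L$ is negative definite, which gives the first statement. Let $c\ne v$ be in $\cA(z)$, with $c^2=-2$. If $v$ is a unit, then $(c,v)$ is odd, hence $\pm1$, and $c+(c,v)v$ is a unit. Otherwise $(c\pm v)/2$ are non-zero vectors of $z^\perp\cap L$ whose squares add up to $-2$, so both are units.
\end{proof}

\subsection{The strata}
From here until Section~\ref{sec:pic} we assume $N\ge15$. For $3\le d\le N$ write $L=L_d\oplus\langle e_1,\dots,e_{N-d}\rangle$, where the $e_i$ are orthogonal units. This gives a finite map $\cF(d)\to\cF$. Let $Z_d$ be its image. For $d\equiv3,4,5$ let $Y_d\subset Z_d$ be the image of the unigonal divisor of $\cF(d)$; it is defined by a characteristic vector $u\in L_d$ of square $-1,-2,-3$ respectively.

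These are irreducible closed subvarieties, of dimensions $d$ and $d-1$. By the uniqueness of $L_d$, any $N-d$ orthogonal units with odd orthogonal complement define the same $Z_d$ and $Y_d$.

\begin{definition}\label{dfn:tower}
The set $\Tower$, the integers $t(X)$, and the \emph{successors} of $X\in\Tower$ are given by the following table.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{llll}
\toprule
$X$ & range & $t(X)$ & successors\\
\midrule
$Z_d$ & $14\le d\le N$ & $N-d$ & $Z_{d-1}$, and $Y_d$ if it is listed below\\
$Z_{13}$ & & $N-14$ & $Y_{13}$\\
$Y_d$ & $d=12,13$ & $N-d$ & $Y_{d-1}$\\
$Y_d$ & $11\le d\le N$, $d\equiv3$, $d\ne N-1$ & $N-d+1$ & none\\
$Y_N$ & $N\equiv4$ & $1$ & $Y_{N-1}$\\
$Y_{N-1}$ & $N\equiv4$ & $4$ & none\\
\bottomrule
\end{tabular}
\end{center}
\end{definition}

A successor $Y$ of $X$ is a divisor in $X$, and $t(Y)>t(X)$ except that $t(Z_{13})=t(Z_{14})$. The components of $\supp\Delta$ are the successors of $Z_N=\cF$, and they have $t=1$. The positive values of $t$ are $1,\dots,N-12$ and $N-10$. For $N=19$, the centers in the Main Theorem are thus $Z_{17},Z_{16},Z_{15},Z_{14},Y_{13},Y_{12},Y_{11}$, for $k=2,3,4,5,6,7,9$.

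\begin{remark}
Our $t$ is the function $t_N$ of \cite[\S5.4]{LO}. The list there has further members, each contained in one of ours with the same value of $t$, so the centers agree. Item (3) of Prediction 5.1.1 also names $Z_{10}$ at $k=N-10$. This is a slip: the remark following the prediction assigns $Z_{10}$ to $k=N-14$, in agreement with our theorem.
\end{remark}

\begin{proposition}\label{prp:strata}
Let $X\in\Tower$, $X\ne Z_{13}$. Then $\nu\ge t(X)$ on $X$, with equality outside the successors of $X$.
\end{proposition}
\begin{proof}
Let $B\subset L$ be spanned by $e_1,\dots,e_{N-d}$ if $X=Z_d$, and by these vectors and $u$ if $X=Y_d$. Up to sign, the units of $B$ are the $e_i$, together with $u$ if $u^2=-1$. For $X=Z_d$ the lattice $B$ contains no characteristic vector of $L$. For $X=Y_d$ the characteristic vectors in $B$ are those with all coordinates odd. Square $-2$ occurs only when $N\equiv4$: once up to sign if $d=N$, and twice if $d=N-1$. In every case $B$ contains exactly $t(X)$ elements of $\cA$.

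Now let $z\perp B$ and $x=\pi[z]$, with $\nu(x)>t(X)$. If $\cA(z)$ consists of a single vector of square $-2$, then $X=Z_N$, $N\equiv 4$ and $x\in Y_N$. Otherwise Lemma~\ref{lmm:units} gives a unit $e\in\cA(z)$ outside $B$, and shows that $e\in L_d$.

Suppose $X=Z_d$. If $e$ is characteristic in $L_d$, then $d\equiv3$ and $x\in Y_d$. If it is not, then $e^\perp\cap L_d$ is odd and $x\in Z_{d-1}$.

Suppose $X=Y_d$. Then $(u,e)$ is odd and $(u,e)^2<-u^2\le3$. So $d\equiv4,5$, the lattice $e^\perp\cap L_d$ is odd, and $u+(u,e)e$ is a characteristic vector of it, of square $u^2+1$. Hence $x\in Y_{d-1}$.
\end{proof}

Let $W\subset\cF$ be the image of the hyperplanes $c^\perp$ with $c$ characteristic and $10-N\le c^2<0$. It is a finite union of Heegner divisors.

\begin{lemma}\label{lmm:W}
We have $Z_{13}\cap W\subset Y_{13}$, and $Z_{10}=\{x\in\cF\setminus W\mid\nu(x)\ge N-10\}$.
\end{lemma}
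\begin{proof}
Suppose that $z$ is orthogonal to $e_1,\dots,e_{N-d}$ and to such a $c$. The projection $c'$ of $c$ to $L_d$ is characteristic, hence non-zero, and is orthogonal to $z$. Since each $(c,e_i)$ is odd,
\[
0>c'^2\ge c^2+N-d\ge10-d .
\]
For $d=13$ this gives $\pi[z]\in Y_{13}$, and for $d=10$ it is impossible. Conversely, if $\pi[z]\notin W$, then $\cA(z)$ consists of orthogonal units. Any $N-10$ of them have odd complement, since otherwise their sum would be characteristic of square $10-N$.
\end{proof}

\section{Automorphic forms adapted to the tower}\label{sec:forms}

\subsection{Set up, and statement of the result}
Fix a sufficiently divisible $\delta>0$, so that $\delta\lambda$ is very ample on $\cF^*$ and $\delta\Delta$ is Cartier on $\cF$. Let
\[
R:=\bigoplus_{w,m\in\delta\ZZ,\ m\ge0}H^0(\cF,w\lambda+m\Delta).
\]
Its part $M$ with $m=0$ is the section ring of $(\cF^*,\delta\lambda)$, and is finitely generated. The \emph{slope} of an element of degree $(w,m)\ne(0,0)$ is $w/m$; elements of $M$ of positive degree have slope $\infty$.

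An element of degree $(w,m)$ is a $\Gamma$-invariant meromorphic function on the cone over $\cD$, homogeneous of degree $-w$, with polar divisor at most $m\pi^*\Delta$. Every such function is algebraic, because it becomes a holomorphic automorphic form after multiplication by a suitable element of $M$. As a section, it vanishes at $\pi[z]$ exactly when its product with $\prod_{v\in\cA(z)}(v,\cdot)^m$ vanishes at $z$.

The rest of this section proves the following.

\begin{theorem}\label{thm:sections}
For every $X\in\Tower$ there is a homogeneous $s_X\in R$ of slope $t(X)$ which has no zeros on $X$ outside the successors of $X$.
\end{theorem}

\subsection{Poincar\'e series}
Fix a sufficiently divisible multiple $m_0>N+2$ of $2\delta$. For $k\ge0$ put
\[
P_k(z):=\sum_{I\subset\cA,\ |I|=k}\ \prod_{v\in I}(v,z)^{-m_0}.
\]

\begin{lemma}\label{lmm:poincare}
The series $P_k$ defines an element of $R$ of degree $(km_0,m_0)$. It vanishes where $\nu>k$, and it does not vanish where $\nu=k$.
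\end{lemma}
\begin{proof}
Fix a norm on $L_{\mathbb R}$, and let $z$ vary in a compact subset of the cone over $\cD$. Since $z^\perp\cap L_{\mathbb R}$ is definite, there is a constant $C$ with $\|v\|^2\le C(|(v,z)|^2+|v^2|)$ for all real $v$. Hence $\sum_{v\in\cA}|(v,z)|^{-m_0}$ converges uniformly once finitely many terms are omitted. The same then holds for the elementary symmetric functions of the remaining terms. Each omitted term occurs in $P_k$ with degree at most one, and $P_k$ is $\Gamma$-invariant. This proves the first statement.

After multiplication by $\prod_{v\in\cA(z)}(v,\cdot)^{m_0}$, the term indexed by $I$ is non-zero at $z$ exactly when $I\supset\cA(z)$. There is no such $I$ if $\nu>k$, and exactly one if $\nu=k$.
\end{proof}

By Proposition~\ref{prp:strata} we may take $s_X:=P_{t(X)}$ for all $X\ne Z_{13}$.

\subsection{A Borcherds product}
We use Borcherds' theorem \cite[Thm.~13.3]{B98}, with the finiteness of the character from \cite{B00}, in the following form. Put $q=e^{2\pi i\tau}$. Let $f_\gamma=\sum_lf_\gamma[l]q^l$, for $\gamma\in\Lambda^\vee/\Lambda$, be holomorphic on the upper half plane, with rational coefficients and finitely many terms of negative exponent. Suppose that
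\begin{equation}\label{weil}
f_\gamma(\tau+1)=e^{\pi i\gamma^2}f_\gamma(\tau),\qquad
f_\gamma(-1/\tau)=\tfrac12(\tau/i)^{1-N/2}\sum_{\gamma'}e^{-2\pi i(\gamma,\gamma')}f_{\gamma'}(\tau).
\end{equation}
Then $\sum f_y[y^2/2]\,y^\perp$, summed over $y\in\Lambda^\vee/\pm1$ with $y^2<0$, is the pull-back of a $\QQ$-divisor on $\cF$ of class $\frac12f_0[0]\lambda$.

Recall the functions $\eta=q^{1/24}\prod_{j\ge1}(1-q^j)$ and
\[
\theta_2=\sum_{j\in\ZZ}q^{(j+1/2)^2/2},\qquad\theta_3=\sum_{j\in\ZZ}q^{j^2/2},\qquad\theta_4=\sum_{j\in\ZZ}(-1)^jq^{j^2/2}.
\]
They have no zeros in the upper half plane.

\begin{lemma}\label{lmm:borcherds}
Let $N\ge3$. Let $a_2,a_3,a_4$ be series of the above kind which transform like $\theta_2^{2-N},\theta_3^{2-N},\theta_4^{2-N}$, that is,
\begin{align*}
(a_2,a_3,a_4)(\tau+1)&=(e^{\pi i(2-N)/4}a_2,\,a_4,\,a_3)(\tau),\\
(a_2,a_3,a_4)(-1/\tau)&=(\tau/i)^{1-N/2}(a_4,a_3,a_2)(\tau).
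\end{align*}
Write $a_3=\sum\alpha(j)q^{j/2}$ and $a_2=\sum\sigma(j)q^{j/8}$. Then
\[
\tfrac12\alpha(0)\lambda\ \sim_\QQ\ \sum_v\alpha(v^2)\,v^\perp+\tfrac12\sum_c\sigma(c^2)\,c^\perp ,
\]
where $v$ runs over all vectors of $L$ of negative square, and $c$ over the characteristic ones, both up to sign. Here we identify $\QQ$-divisors on $\cF$ with their pull-backs.
\end{lemma}
\begin{proof}
Put $f_0=\frac12(a_3+a_4)$, $f_\xi=\frac12(a_3-a_4)$ and $f_\zeta=f_{\zeta'}=\frac12a_2$. Modulo $2$ we have $\xi^2=1$ and $\zeta^2=\zeta'^2=(2-N)/4$. Moreover $\zeta'=\zeta+\xi$, and $(\xi,\zeta)=\frac12$ modulo $1$. These equalities give \eqref{weil}, and Borcherds' theorem applies.
\end{proof}

Since $\eta^{12}(\tau+1)=-\eta^{12}(\tau)$ and $\eta^{12}(-1/\tau)=(\tau/i)^6\eta^{12}(\tau)$, we may take
\[
(a_2,a_3,a_4)=\eta^{-12}\,(-\theta_2^{14-N},\ \theta_3^{14-N},\ -\theta_4^{14-N}).
\]
The expansions begin with
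\[
a_3=q^{-1/2}+2(14-N)+\cdots,\qquad -a_2=2^{14-N}q^{(10-N)/8}\bigl(1+(26-N)q+O(q^2)\bigr).
\]
Thus $(N-14)\lambda+\sum_{\text{units}}e^\perp\sim_\QQ-\frac12\sum\sigma(c^2)c^\perp$. If $N\le26$, only the two displayed terms of $-a_2$ can have negative exponent, and the right side is effective. Adding to both sides the hyperplanes of the characteristic vectors of square $-2$, we obtain the following.

\begin{corollary}\label{crl:psi}
There is a rational section $\Psi$ of $m_0((N-14)\lambda+\Delta)$ whose zeros and poles lie in $W$. It has no poles if $N\le26$.
\end{corollary}

For $N\le26$ we take $s_{Z_{13}}:=\Psi$. By Lemma~\ref{lmm:W}, this proves Theorem~\ref{thm:sections} in that range.

\subsection{Removing the poles for $N\ge27$}\label{subsec:large}
We need two general facts.
\begin{itemize}
\item[(G)] Let $G$ be the zero set of $r$ regular functions on a normal variety of dimension $d$, and let $G=G_1\cup G_2$ with $G_i$ closed. If neither $G_i$ contains a neighborhood in $G$ of the point $p\in G$, then $\dim(G_1\cap G_2)\ge d-r-1$. This is Grothendieck's connectedness theorem \cite[XIII, Thm.~2.1]{SGA}, applied to the completed local ring at $p$, which is a domain by normality.
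\item[(Z)] If a line bundle on a projective variety has finite base locus, then some positive power of it is globally generated (Zariski \cite{Zar}; see \cite[Rem.~2.1.32]{Laz}).
\end{itemize}
Put $n:=N-14$ and $r:=N-10$.

\subsubsection{Separating $Z_{10}$ from the poles}
Let $C:=\Spec M$, a normal cone of dimension $N+1$ over $\cF^*$. Let $C^\circ$ and $K$ be the parts of the punctured cone lying over $\cF\setminus W$ and $Z_{10}$. The quotients
\[
g_j:=P_j/\Psi,\qquad0\le j<r,
\]
are rational functions on $C$, of weight $(j-n)m_0$, and are regular on $C^\circ$. Let $A:=M[g_0,\dots,g_{r-1}]$, and let $C'$ be the normalization of $\Spec A$. The map $C'\to C$ is an isomorphism over the open set where all $g_j$ are regular, so we regard $C^\circ$ as open in $C'$.

Let $G\subset C'$ be the common zero set of the $g_j$. It is finite over $C$. By Lemma~\ref{lmm:poincare}, the common zeros of $P_0,\dots,P_{r-1}$ are the points with $\nu\ge r$. Hence $G\cap C^\circ=K$ by Lemma~\ref{lmm:W}. So $G$ is the union of the closed sets $\overline K$ and $G\setminus C^\circ$. Their intersection $\overline K\setminus K$ lies over the cone on $\cF^*\setminus\cF$, and therefore has dimension at most $2$. Since $(N+1)-r-1=10$, fact (G) shows that $G=\overline K$ near every point of $\overline K$.

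Thus $\overline K$ and $G\setminus\overline K$ are disjoint closed $\CC^*$-stable subsets of the affine variety $C'$. Choose a regular function on $C'$ equal to $1$ on the first and to $0$ on the second, and let $h$ be its component of weight $0$. All $g_j$ vanish along each polar divisor of $\Psi$, so the generic point of the cone over that divisor lies in $G\setminus\overline K$. Therefore \emph{$h$ is a rational function on $\cF$, integral over the weight $0$ part $A_0$ of $A$, which equals $1$ on $Z_{10}$ and vanishes along every polar divisor of $\Psi$.}

\subsubsection{Construction of $s_{Z_{13}}$}
The algebra $A_0$ has fraction field $\CC(\cF)$, because it contains $g_0H^0(\cF^*,nm_0\lambda)$. It is generated by finitely many non-trivial monomials in the $g_j$ and in homogeneous generators of $M$. Each of these has weight $0$, so it involves some $g_j$ with $j\le n$; for such $j$ the section $P_j$ vanishes on $Z_{13}$. Taking suitable powers of the monomials, we find $a>0$ and $\mu_1,\dots,\mu_l\in R$, of the same degree as $\Psi^a$ and vanishing on $Z_{13}$, such that $A_0$ is integral over $\CC[\mu_1/\Psi^a,\dots,\mu_l/\Psi^a]$.

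Let $Q$ be the normalization in $\CC(\cF)$ of the closure of the image of $[\Psi^a:\mu_1:\dots:\mu_l]$. It is finite over $\PP^l$, so the $\mu_i$ have finitely many common zeros on $Q$. The function $h$ is regular on the affine chart $\{\Psi^a\ne0\}$ of $Q$, and $\cF\setminus W$ maps regularly to that chart. The irreducible set $Z_{13}\setminus W$, which contains $Z_{10}$, maps to a single common zero $o$ of the $\mu_i$. Since $h(o)=1$, no polar divisor of $\Psi$ is contracted to $o$.

Let $Q'\to Q$ be the blow-up of the base ideal of the $\mu_i$ at the common zeros other than $o$. Inside the constant sheaf of rational sections of $am_0(n\lambda+\Delta)$, consider the line bundle on $Q'$ generated by the $\mu_i$ away from $o$, and by $\Psi^a$ near $o$. Its base locus is contained in $\{o\}$. By (Z), its $b$-th power has a section $s$ with $s(o)\ne0$, for some $b>0$.

We claim that $s\in R$. Let $E\subset\cF$ be a prime divisor. If its center on $Q'$ is not $\{o\}$, then some $s/\mu_i^b$ is regular along $E$. If its center is $\{o\}$, then both $s/\Psi^{ab}$ and $\Psi$ are regular along $E$. Either way $s$ has no pole on $E$, which proves the claim. On $Z_{13}\setminus W$ the function $s/\Psi^{ab}$ is a non-zero constant. By Lemma~\ref{lmm:W} we may take $s_{Z_{13}}:=s$, and Theorem~\ref{thm:sections} is proved.\qed

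\section{Proof of the Main Theorem}\label{sec:proof}
From now on we use only Theorem~\ref{thm:sections}, the table of Definition~\ref{dfn:tower}, and the bound $\dim(\cF^*\setminus\cF)\le1$.

\subsection{Finite generation}
For $X\in\Tower$, with normalization $\widetilde X$, let
\[
R(X):=\bigoplus_{w,m\in\delta\ZZ,\ m\ge0}H^0(\widetilde X,w\lambda+m\Delta).
\]
Let $S_X\subset R$ be the $M$-algebra generated by $s_X$ and by the $s_Y$ for all iterated successors $Y$ of $X$.

\begin{proposition}\label{prp:finite}
$R(X)$ is a finite $S_X$-module. In particular $R=R(Z_N)$ is finitely generated.
\end{proposition}
\begin{proof}
First, the part of $R(X)$ with any fixed $m$ is a finite $M$-module. For $m=0$ it is the section ring of $\delta\lambda$ on the normalization of the closure of $X$ in $\cF^*$, because the boundary has codimension at least $2$ there. The part with given $m$ embeds in this one, through multiplication by a non-zero section of $w_1\lambda-m\Delta$ on $\widetilde X$, with $w_1\gg0$.

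We now use induction on $\dim X$. Choose Weil divisors $0=D_0<D_1<\dots<D_l=\operatorname{div}(s_X|_{\widetilde X})$ on $\widetilde X$ with each $D_{i+1}-D_i$ prime. Let $I_i\subset R(X)$ be the ideal of sections vanishing on $D_i$. The prime divisor $D_{i+1}-D_i$ maps onto a successor $Y$ of $X$, and $\cO(-D_i)/\cO(-D_{i+1})$ pushes forward to a torsion-free coherent sheaf on $Y$. As $\lambda$ is ample, that sheaf embeds in $\cO_Y(w_2\lambda)^{\oplus b}$ for some $w_2$ and $b$. Hence $I_i/I_{i+1}$ embeds $R$-linearly in $R(Y)^{\oplus b}$, and is finite over $S_X$ by induction.

Since $\widetilde X$ is normal, $I_l$ and $s_XR(X)$ agree for all but finitely many $m$. So $I_l/s_XR(X)$ is finite over $M$. It follows that $R(X)/s_XR(X)$ is finite over $S_X$. Lifts of homogeneous generators generate $R(X)$, by induction on $m$.
\end{proof}

For rational $k\ge0$, a superscript $(k)$ will denote the subring spanned by the constants and the elements of slope $k$. For $k>0$ the ring $R^{(k)}$ is finitely generated, being a ring of $\CC^*$-invariants of $R$. It is a Veronese subring of the graded domain $R(\cF,\lambda+\frac1k\Delta)$, which is therefore finitely generated too. The case $\beta=0$ is the theorem of Baily and Borel. This proves Item~(1).

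\begin{corollary}\label{crl:slopes}
$R(X)$ has no non-zero element of slope less than $t(X)$, and $\dim\Proj R(X)^{(t(X))}\le1$.
\end{corollary}
\begin{proof}
A homogeneous element of the domain $R(X)$ satisfies an integral equation whose coefficients lie in $S_X$ and have the same slope. The generators of $S_X$ have slope at least $t(X)$, and at most two of them have slope $t(X)$.
\end{proof}

\subsection{The chambers}
Write $\cF_k:=\cF(N,1/k)=\Proj R^{(k)}$ for rational $k>0$. This is a normal projective variety.

\begin{lemma}\label{lmm:open}
The map $\cF\dashrightarrow\cF_k$ is an open immersion on $\Omega_k:=\bigcup_{t(X)<k}\{s_X\ne0\}$. If $k>1$, the complement of $\Omega_k$ has codimension at least $2$ both in $\cF$ and in $\cF_k$.
\end{lemma}
\begin{proof}
Let $t(X)<k$, and let $f\in M$ be homogeneous of positive degree and zero on $\cF^*\setminus\cF$. The open set $\{fs_X\ne0\}\subset\cF$ is affine, with coordinate ring $R[1/fs_X]_{0,0}$. Some $f^as_X^b$ with $a,b>0$ has slope $k$, and it defines a chart of $\cF_k$ with the same ring. These open sets cover $\Omega_k$.

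If $k>1$, then $\Omega_k$ contains $\cF\setminus\supp\Delta$ and the generic points of $\supp\Delta$. So its complement in $\cF$ has codimension at least $2$. Consequently, for sufficiently divisible $a$, every section of $\cO(a)$ over $\Omega_k$ extends to $\cF_k$. A prime divisor $E\subset\cF_k\setminus\Omega_k$ would contradict this, since $\cO(E)\otimes\cO(a)$ is globally generated for large $a$.
\end{proof}

Let $V:=\Spec R$, with its action of $(\CC^*)^2$. For $p\in V$, let $\Sigma(p)$ be the set of slopes of the non-constant homogeneous elements that do not vanish at $p$. Since $R$ is integral over $S_\cF$, this set can be computed from monomials in the generators of $S_\cF$. So $\Sigma(p)$ is empty, or is a closed interval of $\QQ\cup\{\infty\}$ whose ends are values of $t$ or $\infty$.

The variety $\cF_k$ is the good quotient of
\[
V_k:=\{p\in V\mid k\in\Sigma(p)\}
\]
by $(\CC^*)^2$. Hence \emph{$\cF_k$, with its birational map from $\cF$, is locally constant in $k$ away from the values of $t$.}

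Let $J_X\subset R$ be the ideal of sections vanishing on $X$, and let $V(X)\subset V$ be its zero set.

\begin{lemma}\label{lmm:min}
If $\Sigma(p)$ contains a finite slope, then $p\in V(X)$ for some $X\in\Tower$ with $t(X)=\min\Sigma(p)$.
\end{lemma}
\begin{proof}
We have $V(\cF)=V$. Choose $X$ of least dimension with $p\in V(X)$. For each successor $Y$ of $X$, some homogeneous element of $J_Y$ is non-zero at $p$. Multiply these together, and by an element of finite slope that is non-zero at $p$. The product $f$ has $m>0$, satisfies $f(p)\ne0$, and vanishes at all zeros of $s_X$ on $X$. So a power of $f$ is divisible by $s_X$ in $R(X)$.

As $R(X)$ is finite over $R/J_X$, the point $p$ lifts to $\Spec R(X)$. Hence $s_X(p)\ne0$, and $t(X)\in\Sigma(p)$. Elements of smaller slope lie in $J_X$, by Corollary~\ref{crl:slopes}.
\end{proof}

\subsection{The walls}
Let $k>0$ be a value of $t$, and let $k^-<k<k^+$ be rational numbers close to $k$. The inclusions $V_{k^\pm}\subset V_k$ induce the birational morphisms $\phi_\pm\colon\cF_{k^\pm}\to\cF_k$.

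\subsubsection{The exceptional locus of $\phi_+$}
Suppose $t(X)=k$. Then $X$ meets $\Omega_{k^+}$. Its strict transform in $\cF_{k^+}$ is therefore birational to $X$, and equals $\Proj(R/J_X)^{(k^+)}$, the image of $V(X)\cap V_{k^+}$. The morphism $\phi_+$ maps it into $\Proj(R/J_X)^{(k)}$, which has dimension at most $1$ by Corollary~\ref{crl:slopes}. As $\dim X\ge10$, the strict transform is contracted. In particular $1/k$ is a wall, and Item~(2) is proved.

Conversely, let $p\in V_{k^+}$, so that $\min\Sigma(p)\le k$ and $\max\Sigma(p)>k^+$. If $\min\Sigma(p)=k$, then $p$ maps to one of these strict transforms, by Lemma~\ref{lmm:min}. Otherwise there are homogeneous $f$ and $g$, non-zero at $p$, of slopes less than $k$ and greater than $k^+$ respectively. Then $\Spec R[1/fg]_{0,0}$ is a chart of both $\cF_{k^+}$ and $\cF_k$, so $\phi_+$ is a local isomorphism at the image of $p$. The exceptional locus is thus as stated in Item~(3).

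\subsubsection{The case $k\ge2$}
By Lemma~\ref{lmm:open}, the varieties $\cF$, $\cF_k$ and $\cF_{k^\pm}$ are isomorphic in codimension $1$, so $\phi_\pm$ are small. On $\cF_{k^\pm}$ the class $k^\pm\lambda+\Delta$ is ample, and $k\lambda+\Delta$ is pulled back from $\cF_k$. The identity
\[
(k^\pm-k)\Delta=k^\pm(k\lambda+\Delta)-k(k^\pm\lambda+\Delta)
\]
shows that $-\Delta$ is $\phi_+$-ample and $\Delta$ is $\phi_-$-ample. Hence the diagram is a $\Delta$-flip.

\subsubsection{The case $k=1$}
The union of the $X$ with $t(X)=1$ is $\supp\Delta$, so it remains to consider $\phi_-$. Let $f$ be a section of $w\lambda$ on $\cF\setminus\supp\Delta$, with $w\ge0$. We claim that it extends to a section of $w(\lambda+\Delta)$. If not, then after replacing $f$ by a power it is a section of $w\lambda+m\Delta$, with $m>w$, that does not vanish on some component $X$ of $\supp\Delta$. This contradicts Corollary~\ref{crl:slopes}, since $t(X)=1$. Therefore
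\begin{equation}\label{end}
\cF(N,\beta)=\Proj R(\cF\setminus\supp\Delta,\lambda)\qquad\text{for all }\beta\ge1 .
\end{equation}
So $\phi_-$ is an isomorphism, and the Main Theorem is proved.\qed

\begin{remark}
For $N=19$, the Torelli theorem and Shah's work \cite{Shah} identify $\cF\setminus\supp\Delta$ with the locus of quartics with ADE singularities in the GIT quotient. The complement of that locus has codimension at least $2$, and the residue $2$-form identifies $\lambda$ with the GIT polarization. So \eqref{end} recovers the result of \cite{LO} that $\cF(19,1)$ is the GIT moduli space of quartics. The same argument applies to $(4,4)$ curves when $N=18$.
\end{remark}

\section{The Picard group of the $D$ tower}\label{sec:pic}
Here $N\ge3$. We recover the three theorems of \cite[\S3.1]{LO} from the description of vector valued forms by triples.

\subsection{Borcherds' relations}
In \cite{LO} these come from counting roots for quasi-pullbacks of Borcherds' form $\Phi_{12}$. Such quasi-pullbacks are again Borcherds products (see \cite{Ma}), which suggests writing their inputs directly. Let $\tau(N)$ be $1$ if $N\equiv3,4$, and $2$ otherwise.

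\begin{proposition}
Let $(s,w)$ be $(26-N,12)$ or $(18-N,132)$, and suppose $s\ge1$. Then
\[
2(w+s(s-1))\lambda\sim_\QQ H_n+2sH_h+\tau(N)\,\mu\,H_u,
\]
where $\mu$ is the sum of the following terms: $2^{s-1}$ if $s<8$; $2s$ if $N\equiv3$; and $1$ if $N\equiv4$.
\end{proposition}
In the two cases, $\mu$ is the number tabulated in \cite{LO} as $\mu(N)$ and $\mu(N+8)$ respectively.
\begin{proof}
Apply Lemma~\ref{lmm:borcherds} to $a_i=\theta_i^s/\eta^{24}$, respectively $a_i=E_4\theta_i^s/\eta^{24}$, where $E_4=1+240q+\cdots$ is the Eisenstein series. Then
\[
a_3=q^{-1}+2sq^{-1/2}+2(w+s(s-1))+\cdots,\qquad a_2=2^sq^{s/8-1}+O(q^{s/8}).
\]
So the nodal, hyperelliptic and unigonal hyperplanes have multiplicities $1$, $2s$ and $\mu$, and no others occur. The ramification indices of $\pi$ along them are $2$, $2$ and $2/\tau(N)$.
\end{proof}

\subsection{The Picard number}
\begin{proposition}
Write $N-2=8j+a$ with $1\le a\le8$. The quotient of $\cD$ by the stable orthogonal group $\widetilde O^+(\Lambda)$ has Picard number $j+1+\dim M_{4j+2-a}(\mathrm{SL}_2(\ZZ))$, where $M_k$ denotes modular forms of weight $k$.
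\end{proposition}
The usual formula for $\dim M_k$ turns this into the four cases listed in \cite{LO}.
\begin{proof}
As in \cite{LO}, we start from the theorem of Bruinier \cite{Bru} and Bergeron--Li--Millson--Moeglin \cite{BLMM}: the Picard number is one more than the dimension of the space of cusp forms of weight $1+N/2$ for the dual of the representation in \eqref{weil}. Split that space under the involution $\zeta\leftrightarrow\zeta'$.

An anti-invariant form is determined by $f_\zeta$, a scalar cusp form with the character of $\eta^{3a}$. These forms make up $\eta^{3a}M_{4j+2-a}(\mathrm{SL}_2(\ZZ))$.

An invariant form is a triple $(a_2,a_3,a_4)$ transforming like the $\theta_i^{N-2}$. It is equivalent to the differential $a_3\theta_3^{2-N}d\tau$ on the modular curve $\PP^1$ of the group generated by $\tau\mapsto\tau+2$ and $\tau\mapsto-1/\tau$. The form is cuspidal exactly when this differential is regular, except for a pole of order at most $j+1$ at the cusp where $\theta_3$ vanishes. Such differentials form a space of dimension $j$.
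\end{proof}

\end{document}
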